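\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\def\C{{\mathbb C}} \def\E{{\mathbb E}} \def\F{{\mathbb F}} \def\P{{\mathbb P}}
\def\Q{{\mathbb Q}} \def\R{{\mathbb R}} \def\Z{{\mathbb Z}}
\def\cA{{\mathcal A}} \def\cE{{\mathcal E}} \def\cG{{\mathcal G}} \def\cI{{\mathcal I}}
\def\pr{{\rm pr}} \def\Ch{{\rm Ch}} \def\Re{{\rm Re}\,}

\begin{document}

\title{Theta series and the number of integer polynomials of small Mahler measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N(d,T)$ be the number of non-zero integer polynomials of degree at most $d$ and Mahler measure at most $T$. We show that $N(d,T)^{1/(d+1)}$ has the order of magnitude of $\max(1,T/\sqrt d)$, uniformly in $d$ and $T$, and that $N(d,T)$ is subexponential in $d$ if and only if $T=o(\sqrt d)$. For $T\leq d^{1/2-\epsilon}$ and $d$ large we prove $N(d,T)\leq \exp(d^{1-\epsilon^2/4})$, in place of the bound $T^{(1+o(1))d}$ of Dubickas and Konyagin. We then apply this estimate to two questions of Varj\'u and Xu, on the irreducibility of polynomials with random multiplicative coefficients and of truncated Fekete polynomials.
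\end{abstract}

\maketitle

\section{Introduction}

There are only finitely many integer polynomials of bounded degree and bounded Mahler measure
$$
M(f):=\exp\int_0^1\log|f(e(x))|\,dx,\qquad e(x):=e^{2\pi i x}.
$$
This finiteness is the starting point of the theory of heights. Its usual proof bounds each coefficient separately by $2^{\deg f}M(f)$ and gives little information when the degree is large. Let $N(d,T)$ be the number of non-zero $f\in\Z[z]$ with $\deg f\leq d$ and $M(f)\leq T$. The problem considered in this article is to decide for which values of $T$ this number grows exponentially with $d$, and at what rate.

Two extreme cases are classical. For $T=1$ one counts products of cyclotomic polynomials, and D.~Boyd and H.~Montgomery \cite{BM} proved that $\log N(d,1)$ is asymptotic to a constant multiple of $\sqrt d$. For $d$ fixed and $T\to\infty$, S.-J.~Chern and J.~Vaaler \cite{ChV} proved that $N(d,T)$ is asymptotic to a volume, which they computed exactly. When $T$ is at most a small power of $d$, the best published upper bound known to us is that of A.~Dubickas and S.~Konyagin \cite{DK}:
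\begin{equation}\label{dk}
N(d,T)\leq T^{(1+\epsilon)d}\qquad (T\geq 1.33,\ d\geq d(\epsilon)).
\end{equation}
In the other direction, Landau's inequality $M(f)\leq\Vert f\Vert_2$ supplies exponentially many polynomials once $T$ is of order $\sqrt d$. (Here $\Vert\cdot\Vert_2$ is the euclidean norm of the sequence of coefficients.) Our main result shows that $\sqrt d$ is the true threshold.

\begin{thm}\label{main}
There is an absolute constant $C$ such that the following hold.
\begin{enumerate}
\item[(i)] For all $d\geq1$ and $T\geq 1$,
$$
\max\Big(1,\frac T{\sqrt{d+1}}\Big)\leq N(d,T)^{1/(d+1)}\leq C\max\Big(1,\frac T{\sqrt{d+1}}\Big).
$$
\item[(ii)] For a sequence $T_d\geq1$, one has $\log N(d,T_d)=o(d)$ if and only if $T_d=o(\sqrt d)$.
\item[(iii)] For all integers $m\geq1$, $d\geq3$ and all $T\geq1$,
$$
\log N(d,T)\leq Cm^2\,\big(d\,T^{2/m}\big)^{\frac{m+1}{m+2}}\log(dT).
$$
In particular $N(d,d^{1/2-\epsilon})\leq\exp(d^{1-\epsilon^2/4})$ for $0<\epsilon\leq\frac12$ and $d\geq d(\epsilon)$.
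\end{enumerate}
\end{thm}

The theorem does not determine the order of $\log N(d,T)$ below the threshold, and we do not expect the exponent in (iii) to be optimal.

The proofs replace the count of integer points by a Gaussian sum, as is customary for euclidean lattices \cite{MO,Ban,Bost}. The region $M(f)\leq T$ is far from being an ellipsoid. However, the Gaussian sum can be evaluated one coefficient at a time, so that the center and the width of each Gaussian may depend on the preceding coefficients. The problem becomes that of \emph{predicting} each coefficient of $f$ from the previous ones. In Section~\ref{sectthreshold} we prove (i) and (ii) with linear predictors chosen from a small family. In Section~\ref{sectpower} we prove (iii) with a non-linear predictor, obtained by applying least squares to $f$ and its first $m$ derivatives simultaneously. The recursion used there is standard in linear estimation \cite{KSH}. It is a relative of Schur's algorithm, by which J.~Dufresnoy and C.~Pisot \cite{DP} confined successive Taylor coefficients in their study of Pisot numbers.

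The remaining sections concern irreducibility. If a polynomial with $d$ coefficients $\pm1$ splits into two factors, one of them has measure at most $d^{1/4}$. By (iii), with $m=3$, this factor belongs to a list of only $\exp(O(d^{14/15}\log d))$ polynomials. Thus much less than $d$ bits of randomness suffice to exclude it.

For independent coefficients the irreducibility problem has been studied by Konyagin \cite{Kon}, by E.~Breuillard and P.~Varj\'u \cite{BV} under the Riemann hypothesis for Dedekind zeta functions, and by L.~Bary-Soroker, D.~Koukoulopoulos and G.~Kozma \cite{BKK}. Recently C.~Kogler \cite{Kog} proved the Odlyzko--Poonen conjecture unconditionally. We consider instead
\begin{equation}\label{fx}
f_X(z):=\sum_{n=1}^dX_nz^{n-1},
\end{equation}
where $n\mapsto X_n\in\{\pm1\}$ is completely multiplicative and the values at the primes are independent uniform signs. Under the same hypothesis as in \cite{BV}, Varj\'u and M.~W.~Xu \cite{VX} proved that $f_X$ is reducible with probability $O(d^{-1/2+\epsilon})$. They suggested that the factors $z\pm1$ might account for this probability (\cite{VX} \S1.1). O.~Klurman and V.~Matei \cite{KM} treated special degrees unconditionally. In Theorem~\ref{thmmult} we prove
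\begin{equation}\label{multintro}
\P(f_X\ \text{is reducible})=\P\big(f_X(1)f_X(-1)=0\big)+O\Big(\frac{\log d}{d}\Big),
\end{equation}
and we show that two non-cyclotomic factors occur with probability at most $\exp(-cd/\log^5d)$. The zero-free half-plane for Dedekind zeta functions announced by Cureton and Thorner (see \cite{CGHN} \S3.1) can presumably replace the Riemann hypothesis in \cite{VX}. The interest of Theorem~\ref{thmmult}, whose proof uses no such input, lies therefore in its error terms.

In Section~\ref{sectfekete} we take for $X_n$ the Legendre symbol $(\frac nq)$, where $q$ is a random prime in $(d,Q]$. Problem~1.2 of \cite{VX} asks for the probability that $f_X$ is irreducible in this model. It is solved there, conditionally, for $Q>4^{\pi(d)}d^4$, where all $2^{\pi(d)}$ sign patterns are equidistributed. In Theorem~\ref{thmfekete} we solve it for $Q\geq\exp(Cd^{14/15}\log d)$. At the lower end of this range only a vanishing proportion of the sign patterns occur. This last theorem, and no other, uses a zero-free half-plane for quadratic Dirichlet $L$-functions, as provided by the preprint \cite{OAI}. For smaller $Q$ we leave the problem open.

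Throughout, $c$ and $C$ denote positive absolute constants whose values may change from line to line.

\section{The threshold $T=\sqrt d$}\label{sectthreshold}

In this section we state the counting lemma used in the whole paper and we prove parts (i) and (ii) of Theorem~\ref{main}.

\subsection{Gaussian sums with moving centers}

For $s>0$ let $\theta(s):=\sum_{n\in\Z}e^{-\pi sn^2}$. This function is decreasing. Comparison with an integral and with a geometric series gives
\begin{equation}\label{thetabounds}
\theta(s)\leq1+s^{-1/2}\quad(s>0),\qquad\theta(s)\leq1+3e^{-\pi s}\quad(s\geq1).
\end{equation}
By Poisson's formula the periodic function $y\mapsto\sum_ne^{-\pi s(n-y)^2}$ has positive Fourier coefficients. Hence it is everywhere at most $\theta(s)$.

\begin{lem}\label{lemcount}
Let $Y\subset\Z^n$ and $s>0$. For $1\leq k\leq n$ let $w_k:Y\to(0,\infty)$ and $c_k:Y\to\R$ be functions that depend only on the first $k-1$ coordinates. Assume that
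$$
\pi s\sum_{k=1}^nw_k(y)\big(y_k-c_k(y)\big)^2+\sum_{k=1}^n\log\theta(sw_k(y))\leq B\qquad\forall y\in Y.
$$
Then $\#Y\leq e^B$.
\end{lem}

\begin{proof}
Summing successively over $y_n,y_{n-1},\ldots,y_1$ one finds
$$
\sum_{y\in Y}\ \prod_{k=1}^n\frac{\exp\big(-\pi sw_k(y)(y_k-c_k(y))^2\big)}{\theta(sw_k(y))}\leq1.
$$
Each term of this sum is at least $e^{-B}$.
\end{proof}

\subsection{The family of multipliers $\cG$}

We use the following result of E.~Carneiro and J.~Vaaler (\cite{CaV} Theorem 1.5). For each $n\geq1$ there is a real trigonometric polynomial $\kappa$ of degree at most $n$ such that
\begin{equation}\label{majorant}
\log|1-e(x)|\leq\kappa(x)\quad\forall x\in\R/\Z,\qquad\widehat\kappa(0)=\frac{\log2}{n+1}.
\end{equation}
The function $\log|1-e(x)|$ has mean $0$ and Fourier coefficients $-1/(2|h|)$ for $h\neq0$. Its distance to $\kappa$ in $L^1$ is $\widehat\kappa(0)$. Thus $|\widehat\kappa(h)|\leq2/|h|$ for $1\leq|h|\leq n$.

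\begin{prop}\label{propfamily}
Let $1\leq n\leq d$. There is a set $\cG\subset1+z\C[[z]]$ with at most $(8ed/n)^{3n}$ elements and the following property. For every non-zero $f\in\C[z]$ of degree at most $d$ there exists $G\in\cG$ such that
$$
\Vert fG\Vert_2^2\leq e^{53}\,4^{d/n}M(f)^2.
$$
\end{prop}

\begin{proof}
Put $J:=3n$. To each $b\in\Z^J$ with $\sum b_j=d$ and $\sum|b_j|\leq9d$ we associate
$$
u_b(x):=\sum_{j=1}^Jb_j\,\kappa(x-j/J),\qquad G_b(z):=\exp\Big(-2\sum_{h=1}^n\widehat{u_b}(h)z^h\Big).
$$
Let $\cG$ be the set of the $G_b$. It has at most $2^J\binom{9d+J}{J}\leq(8ed/n)^{3n}$ elements, and
\begin{equation}\label{modG}
|G_b(e(x))|^2=e^{2\widehat{u_b}(0)-2u_b(x)}=4^{d/(n+1)}e^{-2u_b(x)}.
\end{equation}

On the unit circle one can write $|f(z)|=M(f)\prod_{i=1}^d|1-\alpha_iz|$ with all $|\alpha_i|\leq1$. By the Poisson integral formula, $\log|1-\alpha_ie(x)|$ is the convolution of $\log|1-e(x)|$ with a probability measure on $\R/\Z$ (a Dirac mass if $|\alpha_i|=1$). Hence \eqref{majorant} gives a positive measure $\mu$ of mass $d$ such that
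\begin{equation}\label{fmaj}
|f(e(x))|\leq M(f)\,e^{(\kappa*\mu)(x)}.
\end{equation}

We first move $\mu$ to the points $j/J$. Let $K_n\geq0$ be the Fej\'er kernel, with coefficients $\max(0,1-|h|/n)$, and let $V:=2K_{2n}-K_n$. Then $V$ has degree less than $2n$ and $\widehat V(h)=1$ for $|h|\leq n$. Put $\mu_j:=(V*\mu)(j/J)/J$ for $1\leq j\leq J$. The mean over the points $j/J$ of a trigonometric polynomial of degree less than $J$ equals its integral. Using $|V|\leq2K_{2n}+K_n$ and $\kappa=\kappa*V$ one obtains
$$
\sum_j\mu_j=d,\qquad\sum_j|\mu_j|\leq3d,\qquad(\kappa*\mu)(x)=\sum_j\mu_j\,\kappa(x-j/J).
$$

Next we round the masses $\mu_j$. Let $\sigma_j:=\mu_1+\cdots+\mu_j$, so that $\sigma_0=0$ and $\sigma_J=d$. Let $\xi_j$ be independent random variables of mean $0$ such that $\sigma_j+\xi_j\in\{\lfloor\sigma_j\rfloor,\lceil\sigma_j\rceil\}$. In particular $\xi_0=\xi_J=0$. The integers $b_j:=\mu_j+\xi_j-\xi_{j-1}$ satisfy $\sum b_j=d$ and $\sum|b_j|\leq3d+2J\leq9d$. Moreover
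$$
u_b(x)-(\kappa*\mu)(x)=\sum_{j=1}^J\xi_j\Delta_j(x),\qquad\Delta_j(x):=\kappa\Big(x-\frac jJ\Big)-\kappa\Big(x-\frac{j+1}J\Big).
$$
Since $2n<J$, one has for every $x$
$$
\sum_{j=1}^J\Delta_j(x)^2=J\sum_{|h|\leq n}|\widehat\kappa(h)|^2\,|1-e(h/J)|^2\leq2nJ\Big(\frac{4\pi}J\Big)^2<106.
$$
Each $\xi_j$ takes its values in an interval of length $1$, so Hoeffding's lemma \cite{Hoe} gives $\E\,e^{t\xi_j}\leq e^{t^2/8}$ for $t\in\R$. Thus $\E\,e^{2(\kappa*\mu-u_b)(x)}\leq e^{53}$ for every $x$. Consequently $\int_0^1e^{2(\kappa*\mu-u_b)}dx\leq e^{53}$ for at least one $b$. The assertion follows from \eqref{modG}, \eqref{fmaj} and Parseval's identity.
\end{proof}

\subsection{Proof of Theorem~\ref{main} (i) and (ii)}

Fix $G=\sum g_jz^j\in\cG$. For $f=\sum a_jz^j\in\Z[z]$, the real part of the $k$-th coefficient of $fG$ is $a_k-c_k$, where $c_k:=-\Re\sum_{j<k}a_jg_{k-j}$. We apply Lemma~\ref{lemcount}, with all $w_k=1$, to the polynomials of measure at most $T$ for which $G$ fulfills the inequality of Proposition~\ref{propfamily}. Summing over $G$ we get, for $1\leq n\leq d$ and $s>0$,
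\begin{equation}\label{linear}
\log N(d,T)\leq3n\log(8ed/n)+Cs\,4^{d/n}T^2+(d+1)\log\theta(s).
\end{equation}

(i) For the upper bound we may assume $T\geq\sqrt{d+1}$, since $N(d,T)$ increases with $T$. Take $n=d$ and $s=(d+1)/T^2$ in \eqref{linear}. The first two terms are $O(d)$ and $\theta(s)\leq2T/\sqrt{d+1}$ by \eqref{thetabounds}. The lower bound is trivial for $T<\sqrt{d+1}$. Otherwise let $H:=\lfloor T/\sqrt{d+1}\rfloor\geq1$. By Landau's inequality, every non-zero polynomial of degree at most $d$ with all $|a_j|\leq H$ has measure at most $T$. Hence $N(d,T)\geq(2H)^{d+1}$, and $2H\geq T/\sqrt{d+1}$.

(ii) Assume $T_d=o(\sqrt d)$. Fix $0<\epsilon<1$ and $s>0$, and take $n=\lceil\epsilon d\rceil$ in \eqref{linear}. Then
$$
\limsup_{d\to\infty}\frac1d\log N(d,T_d)\leq3\epsilon\log(8e/\epsilon)+\log\theta(s).
$$
The right hand side tends to $0$ as $\epsilon\to0$ and $s\to\infty$. Conversely, let $k:=\min(\lfloor T^2\rfloor,d+1)$. The polynomials of degree $k-1$ with coefficients $\pm1$ show that $N(d,T)\geq2^k$. Thus $\log N(d,T_d)=o(d)$ forces $T_d^2=o(d)$. \qed

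\section{A power saving below the threshold}\label{sectpower}

Because of the factor $4^{d/n}$, the right hand side of \eqref{linear} is never smaller than $d/\log d$ in order of magnitude. In this section we construct a predictor that adapts itself to $f$, and we prove Theorem~\ref{main} (iii).

We fix $m\geq1$, $d\geq3$ and $f=\sum_{j=0}^da_jz^j\in\Z[z]$ with $a_0\neq0$ and $M(f)\leq T$. We put $R:=7^mT$.

\subsection{The vector of derivatives $F$}

Let $\partial$ be the operator $\partial g(z):=zg'(z)/d$, and consider the polynomial with coefficients in $\R^{m+1}$
$$
F:=(f,\partial f,\ldots,\partial^mf)=\sum_{j=0}^da_j\,(1,v_j)\,z^j,\qquad v_j:=\Big(\frac jd,\frac{j^2}{d^2},\ldots,\frac{j^m}{d^m}\Big)\in\R^m.
$$
We write $\Vert\cdot\Vert$ for the hermitian norm of a vector. The next lemma is a variant of Mahler's inequality $M(\partial f)\leq M(f)$.

\begin{lem}\label{lemmahler}
One has $\int_0^1\log\Vert F(e(x))\Vert\,dx\leq\log R$.
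\end{lem}

\begin{proof}
Let $g\neq0$ be a polynomial of degree at most $d$. With $\alpha$ running through its roots, set
$$
P_1(z):=\frac1d\sum_{|\alpha|\leq1}\frac1{1-\alpha z},\qquad P_2(z):=\frac1d\sum_{|\alpha|>1}\frac1{1-z/\alpha}.
$$
These rational functions are holomorphic, with non-negative real part, in the open unit disk, and $P_1(0)+P_2(0)\leq1$. On the unit circle $(\partial g/g)(z)=P_1(\bar z)+P_2(0)-P_2(z)$. Since $1+|w|\leq\sqrt2\,|1+w|$ when $\Re w\geq0$, one has there, outside a finite set,
$$
\max(1,|\partial g/g|)\leq(1+|P_1(\bar z)|)(1+|P_2(z)|)\leq2\,|1+P_1(\bar z)|\,|1+P_2(z)|.
$$
By Jensen's formula, the mean of $\log\max(1,|\partial g/g|)$ on the circle is thus at most
$$
\log\big(2(1+P_1(0))(1+P_2(0))\big)\leq\log(9/2).
$$
The lemma is clear if $f$ is constant. Otherwise no $\partial^if$ is zero, and
$$
\Vert F\Vert\leq\sqrt{m+1}\;|f|\prod_{i=1}^m\max\big(1,|\partial^if/\partial^{i-1}f|\big).
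$$
One concludes using $\sqrt{m+1}\,(9/2)^m\leq7^m$.
\end{proof}

\subsection{The matrices $S_n$}

Let $E_n$ be the space of real polynomials of degree at most $n$, with its basis of monomials, and let $E_{-1}:=0$. We write $(AF)_j\in\R^{m+1}$ for the coefficient of $z^j$ in $AF$, and $\pr:\R^{m+1}\to\R^m$ for the projection that forgets the first coordinate. For $0\leq n\leq d$ we define
$$
q_n(A):=\sum_{j=0}^n\Vert(AF)_j\Vert^2\quad(A\in E_n),\qquad L_nB:=\pr\,(BF)_n\quad(B\in E_{n-1}).
$$
The quadratic form $q_n$ is positive definite because $a_0\neq0$. We denote its matrix by $\Gamma_n$, with the conventions $q_{-1}=0$ and $\det\Gamma_{-1}=1$. Let $\tau_n$ be the minimum of $q_n$ on $\{A\in E_n\mid A(0)=1\}$. It is attained at a unique $A_n$, which is $q_n$-orthogonal to $zE_{n-1}$. Finally we introduce the symmetric $m\times m$ matrices
$$
S_0:=1,\qquad S_n:=1+L_n\Gamma_{n-1}^{-1}L_n^t\quad(n\geq1).
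$$
Each object with index $n$ defined here depends only on $a_0,\ldots,a_n$.

\begin{prop}\label{propS}
The following properties hold.
\begin{enumerate}
\item[(i)] $\tau_n\leq R^2$ for $0\leq n\leq d$.
\item[(ii)] $\det S_n=\tau_n/a_0^2$ for $0\leq n\leq d$.
\item[(iii)] $1=S_0\leq S_1\leq\cdots\leq S_d$ as quadratic forms.
\item[(iv)] For $1\leq k\leq d$ one has $\tau_k-\tau_{k-1}=r_k^tS_{k-1}^{-1}r_k$, where $r_k:=L_kA_{k-1}$.
\end{enumerate}
\end{prop}

\begin{proof}
For $B\in E_{n-1}$ and $b\in\R$, the definitions give
\begin{gather}
q_n(zB)=q_{n-1}(B),\qquad L_{n+1}(zB)=L_nB,\label{shift}\\
q_n(B+bz^n)=q_{n-1}(B)+\Vert L_nB\Vert^2+\big(a_0b+(Bf)_n\big)^2.\label{top}
\end{gather}
The second identity in \eqref{shift} is used only for $n<d$. In \eqref{top} we have used $v_0=0$.

(i) By Szeg\H{o}'s theorem (\cite{GS} Chapter 3), for an integrable weight $W\geq0$ on the circle, the infimum of $\int|A|^2W$ over complex polynomials with $A(0)=1$ is $\exp\int\log W$. For $W=\Vert F\Vert^2$ this infimum is at most $R^2$ by Lemma~\ref{lemmahler}. Given such an $A$, truncate it at degree $n$ and replace its coefficients by their real parts. By Parseval's identity, the value of $q_n$ at the resulting polynomial is at most $\int|A|^2\Vert F\Vert^2$.

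(ii) The change of variable $b\mapsto b+(Bf)_n/a_0$ has determinant $1$. Hence \eqref{top} gives
$$
\det\Gamma_n=a_0^2\det(\Gamma_{n-1}+L_n^tL_n)=a_0^2\,\det\Gamma_{n-1}\,\det S_n.
$$
Computing instead in the basis $A_n,z,\ldots,z^n$, and using \eqref{shift}, one finds $\det\Gamma_n=\tau_n\det\Gamma_{n-1}$.

(iii) Clearly $S_1\geq1$. For $n\geq1$ and $y\in\R^m$ one has
$$
y^t(S_n-1)y=\max_{0\neq B\in E_{n-1}}\frac{(y^tL_nB)^2}{q_{n-1}(B)}.
$$
By \eqref{shift}, each of these ratios also occurs for $n+1$, with $zB$ in place of $B$.

(iv) Minimizing over $b$ in \eqref{top} shows that $\tau_k$ is the minimum of $q_{k-1}(A)+\Vert L_kA\Vert^2$ over $A\in E_{k-1}$ with $A(0)=1$. Write $A=A_{k-1}+zB$ with $B\in E_{k-2}$. By orthogonality and \eqref{shift},
$$
\tau_k=\tau_{k-1}+\min_{B\in E_{k-2}}\big(q_{k-2}(B)+\Vert r_k+L_{k-1}B\Vert^2\big).
$$
Put $y:=S_{k-1}^{-1}r_k$ and $B:=-\Gamma_{k-2}^{-1}L_{k-1}^ty$ (with $B=0$ if $k=1$). Then $r_k+L_{k-1}B=y$, so the gradient of the convex function to be minimized vanishes at $B$. The minimum is therefore $y^t(S_{k-1}-1)y+y^ty=r_k^tS_{k-1}^{-1}r_k$.
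\end{proof}

\subsection{The weights $w_k$}

Since $A_{k-1}(0)=1$, one has $r_k=a_kv_k+r_k'$, where $r_k'\in\R^m$ depends only on $a_0,\ldots,a_{k-1}$. For $1\leq k\leq d$ we set
$$
w_k:=v_k^tS_{k-1}^{-1}v_k>0,\qquad c_k:=-v_k^tS_{k-1}^{-1}r_k'/w_k.
$$
These two numbers also depend only on $a_0,\ldots,a_{k-1}$. Completing the square gives $r_k^tS_{k-1}^{-1}r_k\geq w_k(a_k-c_k)^2$. Hence, by Proposition~\ref{propS} (i) and (iv),
\begin{equation}\label{budget}
\sum_{k=1}^dw_k(a_k-c_k)^2\leq R^2.
\end{equation}
It remains to show that few weights are small. The reason is that the vectors $v_k$ lie on the moment curve, so that a single matrix of bounded determinant cannot make many of them short.

\begin{lem}\label{lemweights}
{\rm(i)} One has $w_k\geq(dR)^{-2}$ for $1\leq k\leq d$.

{\rm(ii)} For every integer $\ell\geq1$, fewer than $m\ell$ indices $k$ satisfy $w_k<(\ell/d)^{m+1}R^{-2/m}$.
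\end{lem}

\begin{proof}
Let $S:=S_d$. By Proposition~\ref{propS} one has $S\geq1$, $\det S\leq R^2$ and $w_k\geq v_k^tS^{-1}v_k$.

(i) The eigenvalues of $S$ are at most $R^2$, and $\Vert v_k\Vert\geq1/d$.

(ii) Assume that there are at least $m\ell$ such indices. List them in increasing order and let $k_i$ be the one of rank $i\ell$, for $1\leq i\leq m$. The numbers $t_i:=k_i/d$ and their differences $t_j-t_i$, $i<j$, are at least $\ell/d$. Hadamard's inequality for the vectors $S^{-1/2}v_{k_i}$ and Vandermonde's formula give
$$
\prod_{i=1}^mw_{k_i}\geq\frac{\det(v_{k_1},\ldots,v_{k_m})^2}{\det S}\geq R^{-2}\prod_it_i^2\prod_{i<j}(t_j-t_i)^2\geq R^{-2}(\ell/d)^{m(m+1)}.
$$
This contradicts the assumed upper bound on the $w_{k_i}$.
\end{proof}

\subsection{Proof of Theorem~\ref{main} (iii)}

Let
$$
\ell:=\Big\lceil\big(d^{m+1}R^{2+2/m}\big)^{1/(m+2)}\Big\rceil\leq50\,\big(d\,T^{2/m}\big)^{\frac{m+1}{m+2}},\qquad s:=\frac{\ell\log d}{R^2}.
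$$
By Lemma~\ref{lemweights} (ii) one has $sw_k\geq\log d$, with fewer than $m\ell$ exceptions. By \eqref{thetabounds}, the non-exceptional indices contribute at most $3d^{1-\pi}\leq1$ to $\sum_k\log\theta(sw_k)$. For the exceptional indices, Lemma~\ref{lemweights} (i) gives $sw_k\geq d^{-2}R^{-4}$, hence $\theta(sw_k)\leq1+dR^2$.

We now fix $a_0$ and apply Lemma~\ref{lemcount} to the vectors $(a_1,\ldots,a_d)$, using \eqref{budget}. There are at most $2T$ values of $a_0$, since $|a_0|\leq M(f)$. Every polynomial counted by $N(d,T)$ is of the form $z^jf$, with $0\leq j\leq d$ and $f$ as above. Therefore
$$
\log N(d,T)\leq\log\big(2T(d+1)\big)+\pi\ell\log d+1+m\ell\log(1+dR^2)\leq Cm^2\ell\log(dT).
$$
This is the first assertion. For $T=d^{1/2-\epsilon}$ and $m=\lceil1/\epsilon\rceil$, the resulting exponent of $d$ is
$$
1-\frac{2\epsilon(m+1)-1}{m(m+2)}<1-\frac1{m(m+2)}<1-\frac{\epsilon^2}4,
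$$
which gives the second. \qed

\section{Random multiplicative coefficients}\label{sectmult}

In this section we prove \eqref{multintro}. From now on $d$ is larger than a suitable absolute constant.

Let $\Omega$ be the group of sign vectors $X=(X_p)$ indexed by the primes $p\leq d$, and let $\P_0$ be the uniform probability on $\Omega$. We extend $X$ completely multiplicatively and define $f_X$ by \eqref{fx}. Let $\cI$ be the set of primes in $(d/2,d]$, so that $\#\cI\asymp d/\log d$. As in \cite{VX}, we use the fact that for $p\in\cI$ the sign $X_p$ enters only one coefficient of $f_X$.

\subsection{The set $\cE$}

Let $\cE(n)$ be the set of monic irreducible non-cyclotomic $g\in\Z[z]$ such that $g(0)=\pm1$, $\deg g\leq n$ and $M(g)\leq d^{1/4}$. We put $\cE:=\cE(d)$.

The extreme coefficients of $f_X$ are $\pm1$, and $M(f_X)\leq\sqrt d$. The measure is multiplicative, and at least $1$ on non-zero integer polynomials. Hence, if $f_X$ has two non-cyclotomic irreducible factors, equal or not, then $f_X$ is divisible by an element of $\cE$. Theorem~\ref{main} (iii) with $m=3$ gives
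\begin{equation}\label{sizeE}
\#\cE(n)\leq\exp\big(Cn^{4/5}d^{2/15}\log d\big)\qquad(1\leq n\leq d).
\end{equation}

The argument of the next lemma is due to Konyagin \cite{Kon}. It rests on Dobrowolski's theorem \cite{Dob}, in the following weak form: if $\alpha\neq0$ is an algebraic integer of degree at most $d$ that is not a root of unity, then $\log M(\alpha)\geq c/\log^3d$. Here $M(\alpha)$ is the measure of the minimal polynomial of $\alpha$.

\begin{lem}\label{lemkon}
Let $\alpha$ be a root of an element of $\cE$, let $I\subset\{1,\ldots,d\}$, and let $(\eta_j)_{j\in I}$ be independent uniform signs. Then for every $y\in\C$
$$
\P\Big(\sum_{j\in I}\eta_j\alpha^j=y\Big)\leq\exp\big(-c\,\#I/\log^4d\big).
$$
\end{lem}

\begin{proof}
Let $q_1,\ldots,q_r$ be distinct primes with $\Q(\alpha^{q_i})\neq\Q(\alpha)$, and let $n_i:=q_1\cdots q_i$, $n_0:=1$. The fields $\Q(\alpha^{n_i})$ decrease strictly. Indeed, if $\alpha^{n_{i-1}}$ belonged to $\Q(\alpha^{n_i})\subset\Q(\alpha^{q_i})$, then B\'ezout's identity would give $\alpha\in\Q(\alpha^{q_i})$. Thus $r\leq\log_2d$.

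Consequently there is a prime $q$ between $C\log^4d$ and $2C\log^4d$ such that $\Q(\alpha^q)=\Q(\alpha)$. For $C$ large enough, $M(\alpha^q)=M(\alpha)^q>\sqrt d$. By Landau's inequality, $\alpha^q$ is not a root of any non-zero polynomial with at most $d$ terms and coefficients in $\{0,\pm1\}$.

Choose a residue class modulo $q$ whose intersection $I'$ with $I$ has at least $\#I/q$ elements. The $2^{\#I'}$ sums $\sum_{j\in I'}\pm\alpha^j$ are then pairwise distinct. Conditioning on the $\eta_j$ with $j\notin I'$ bounds the probability by $2^{-\#I/q}$.
\end{proof}

\subsection{The cyclotomic factors}

Let $\Phi_r$ be the $r$-th cyclotomic polynomial. It can divide $f_X$ only if $\varphi(r)<d$, which implies $r\leq2d^2$. We recall that a sum of $n$ independent uniform signs takes any given value with probability at most $(1+n)^{-1/2}$.

\begin{lem}\label{lemcyclo}
One has $\sum_{r\geq3}\P_0(\Phi_r\mid f_X)=O(d^{-1}\log d)$, where $\Phi_r\mid f_X$ denotes divisibility.
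\end{lem}

\begin{proof}
Let $\zeta:=e(1/r)$ and $\rho_r:=\P_0(f_X(\zeta)=0)$. For $b\in\Z/r\Z$, let $n_b$ be the number of $p\in\cI$ in the class $b$, and let $Y_b$ be the sum of the corresponding $X_p$. Then $\zeta f_X(\zeta)-\sum_bY_b\zeta^b$ depends only on the $X_p$ with $p\leq d/2$. If the $\zeta^b$, $b\in B$, are linearly independent over $\Q$, then conditioning on everything except $(Y_b)_{b\in B}$ gives
\begin{equation}\label{indep}
\rho_r\leq\prod_{b\in B}(1+n_b)^{-1/2}.
\end{equation}
This applies to any $\varphi(r)$ consecutive residues. Assume that $n_b\leq H$ for all $b$. Averaging over the $r$ choices of the first residue, and using the concavity of $\log(1+x)$, one obtains
\begin{equation}\label{average}
\log\rho_r\leq-\frac{\varphi(r)}{2r}\sum_b\log(1+n_b)\leq-\frac{\varphi(r)}{2r}\,\frac{\#\cI}{H}\,\log(1+H).
\end{equation}

For $\sqrt d<r\leq2d^2$ take $H=2\sqrt d$. Since $\varphi(r)/r\geq c/\log d$, we get $\rho_r\leq\exp(-c\sqrt d/\log d)$. For $r\leq\sqrt d$, the Brun--Titchmarsh inequality allows one to take $H=C\,\#\cI/\varphi(r)\geq d^{1/3}$. Since $\varphi(r)^2/r\geq c\sqrt r$, \eqref{average} gives $\rho_r\leq d^{-c\sqrt r}$. Thus $\sum_{r>r_0}\rho_r=O(1/d)$ for some absolute constant $r_0\geq4$.

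Let $3\leq r\leq r_0$ and $r\neq4$. Then $\zeta^2\notin\Q$, so \eqref{indep} applies to $B=\{1,-1\}$. The prime number theorem for arithmetic progressions gives $n_{\pm1}\geq cd/\log d$. Hence $\rho_r=O(d^{-1}\log d)$.

For $r=4$, the real part of $if_X(i)$ is $X_2\sum_{k\leq d/2}(-1)^kX_k$. It depends only on the $X_p$ with $p\leq d/2$, and the primes in $(d/4,d/2]$ show that it vanishes with probability $O(\sqrt{\log d/d})$. Conditionally on the $X_p$ with $p\leq d/2$, the imaginary part vanishes with probability at most $(1+\#\cI)^{-1/2}$. Hence $\rho_4=O(d^{-1}\log d)$ as well.
\end{proof}

\begin{thm}\label{thmmult}
Let $X$ be uniformly distributed on $\Omega$.
\begin{enumerate}
\item[(i)] The probability that $f_X$ has at least two non-cyclotomic irreducible factors, counted with multiplicity, is at most $\exp(-cd/\log^5d)$.
\item[(ii)] The estimate \eqref{multintro} holds. In particular $f_X$ is reducible with probability $O(\sqrt{\log d/d})$, and with probability $O(d^{-1}\log d)$ when $d$ is odd.
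\end{enumerate}
\end{thm}

\begin{proof}
(i) Condition on the $X_p$ with $p\leq d/2$ and apply Lemma~\ref{lemkon} with $I=\cI$. A given $g\in\cE$ divides $f_X$ with probability at most $\exp(-cd/\log^5d)$. One sums over $g$, using $\#\cE\leq\exp(Cd^{14/15}\log d)$.

(ii) If $f_X$ is reducible and $f_X(1)f_X(-1)\neq0$, then $f_X$ has either two non-cyclotomic irreducible factors or a factor $\Phi_r$ with $r\geq3$. Thus \eqref{multintro} follows from (i) and Lemma~\ref{lemcyclo}. Each of $f_X(\pm1)$ vanishes with probability at most $(1+\#\cI)^{-1/2}$, and both are odd integers when $d$ is odd.
\end{proof}

\section{Truncated Fekete polynomials}\label{sectfekete}

In this section we show that $f_X$ remains irreducible with high probability under laws on $\Omega$ that may have a very small support. We then apply the result to Legendre symbols.

\subsection{Laws of small bias}

The following notion is due to J.~Naor and M.~Naor \cite{NN}.

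\begin{defn}
A probability $\P$ on $\Omega$ is $\delta$-biased if $|\E\,\chi|\leq\delta$ for every non-trivial character $\chi$ of the group $\Omega$.
\end{defn}

For a function $h$ on $\Omega$, let $\Vert h\Vert_A$ be the sum of the absolute values of its Fourier coefficients. This norm is submultiplicative, and it equals $1$ on the indicator function of a coset of a subgroup. If $\P$ is $\delta$-biased and $\E_0$ denotes the expectation for $\P_0$, then
\begin{equation}\label{bias}
|\E\,h-\E_0h|\leq\delta\,\Vert h\Vert_A.
\end{equation}

\begin{lem}\label{lemmod2}
Let $\P$ be $\delta$-biased, and let $g\in\Z[z]$ be monic of degree $n$, with $1\leq n\leq d$ and $g(0)=\pm1$. Then $g$ divides $f_X$ with probability at most $\exp(-cn/\log d)+\delta$.
\end{lem}

\begin{proof}
Each map $X\mapsto X_j$ is a character of $\Omega$. Hence
$$
\lambda:\Omega\to\F_2[z]/(g),\qquad\lambda(X):=\sum_{j=1}^d\frac{1-X_j}2\,z^{j-1}
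$$
is a group homomorphism. If $g$ divides $f_X$ and $f_{X'}$ then, being monic, it divides $(f_X-f_{X'})/2$ in $\Z[z]$, so that $\lambda(X)=\lambda(X')$. The event considered is thus contained in one coset of $\ker\lambda$. By \eqref{bias} its probability is at most $1/\#\lambda(\Omega)+\delta$.

The image of $\lambda$ contains $z^{p-1}$ for each $p\in\cI$. Some interval of $n$ consecutive integers contains at least $n\,\#\cI/(2d)$ elements of $\cI$. Since $z$ is invertible in $\F_2[z]/(g)$, any $n$ consecutive powers of $z$ form a basis of this space. Hence $\lambda(\Omega)$ has dimension at least $cn/\log d$.
\end{proof}

\begin{prop}\label{propbias}
There is an absolute constant $C_0$ such that, if $\P$ is $\delta$-biased with $\delta\leq\exp(-C_0d^{14/15}\log d)$, then $f_X$ is irreducible with probability $1-O(d^{-2/5})$.
\end{prop}

\begin{proof}
A reducible $f_X$ has a factor that is cyclotomic or belongs to $\cE$. We consider four classes of such factors.

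\emph{Elements of $\cE$ of degree $n>d^{3/4}$.} In this range $n^{4/5}d^{2/15}\leq nd^{-1/60}$. By \eqref{sizeE} and Lemma~\ref{lemmod2}, their total contribution is at most
$$
\sum_{d^{3/4}<n\leq d}\exp\big(Cnd^{-1/60}\log d-cn/\log d\big)+\delta\,\#\cE.
$$
This is $O(1/d)$ if $C_0$ is large enough.

\emph{Elements of $\cE$ of degree $n\leq d^{3/4}$.} Let $\alpha$ be a root of such an element $g$, and let $K:=\lfloor d^{4/5}\rfloor$. Let $\Sigma$ be the set of algebraic integers in $\Q(\alpha)$ whose conjugates all have modulus at most $d$. Two distinct elements of $\Sigma$ differ by at least $1$ in some complex embedding. Cutting $[-d,d]^2$ into squares of side $1/2$ thus gives $\#\Sigma\leq(4d)^{2n}$. If $f_X(\alpha)=0$, then
$$
\beta_X:=\sum_{j=1}^KX_j\alpha^{j-K}=-\sum_{j=K+1}^dX_j\alpha^{j-K}
$$
belongs to $\Sigma$. Indeed, the first expression bounds $\beta_X$ at the embeddings where $|\alpha|\geq1$. The second bounds it at the other embeddings, and shows that it is an algebraic integer.

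Lemma~\ref{lemkon}, applied to the set of primes in $(K/2,K]$, gives
$$
\P_0(\beta_X\in\Sigma)\leq(4d)^{2n}\exp(-cK/\log^5d).
$$
Let $\cA$ be the union of the events $\{\beta_X\in\Sigma\}$ over $g\in\cE(d^{3/4})$. By \eqref{sizeE} there are at most $\exp(Cd^{11/15}\log d)$ of them, so $\P_0(\cA)=O(1/d)$. The event $\cA$ depends only on the $X_p$ with $p\leq K$, hence it is a disjoint union of at most $2^K$ cosets. By \eqref{bias}, $\P(\cA)\leq\P_0(\cA)+2^K\delta=O(1/d)$.

\emph{The $\Phi_r$ with $\log^3d<\varphi(r)<d$.} By Lemma~\ref{lemmod2} they contribute at most $2d^2(\exp(-c\log^2d)+\delta)=O(1/d)$.

\emph{The $\Phi_r$ with $\varphi(r)\leq\log^3d$.} There are at most $2\log^6d$ of them. Fix one and let $\zeta:=e(1/r)$. Choose $\omega\in\{1,i\}$ such that $|\Re(\omega\zeta^p)|\geq1/\sqrt2$ for at least half of the $p\in\cI$, and set
$$
\Lambda(X):=\sum_{j=1}^dX_j\,\Re(\omega\zeta^j).
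$$
Then $|\Lambda|\leq\Vert\Lambda\Vert_A\leq d$, and $\Lambda(X)=0$ whenever $\Phi_r$ divides $f_X$. Condition on the $X_p$ with $p\leq d/2$. The Littlewood--Offord inequality of Erd\H{o}s \cite{Erd} gives, for every interval $U$ of length $|U|\geq1$,
\begin{equation}\label{lo}
\P_0(\Lambda\in U)\leq C\,|U|\,(\#\cI)^{-1/2}.
\end{equation}

We transfer this bound to $\P$ by the usual device of a polynomial majorant. Let $D$ be the least odd integer $\geq d^{14/15}$, let $\Ch_D$ be the Chebyshev polynomial of degree $D$, and let $h(y):=(\Ch_D(y)/(Dy))^2$. Since $\Ch_D(\sin t)=\pm\sin Dt$, the polynomial $h$ satisfies
$$
h(0)=1,\qquad0\leq h(y)\leq\min\big(1,(Dy)^{-2}\big)\quad\forall y\in[-1,1].
$$
The sum of the absolute values of its coefficients is at most $(1+\sqrt2)^{2D}\leq6^D$. Hence $\Vert h(\Lambda/d)\Vert_A\leq6^D$. Using \eqref{bias}, and then \eqref{lo} on consecutive intervals of length $d/D$, one obtains
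$$
\P(\Lambda=0)\leq\E_0\,h(\Lambda/d)+6^D\delta\leq C\,\frac dD\,(\#\cI)^{-1/2}+6^D\delta=O\big(d^{-13/30}\sqrt{\log d}\big).
$$
The sum over $r$ is $O(d^{-2/5})$.
\end{proof}

\subsection{The Legendre symbols}

For $\frac12\leq\sigma<1$, let $(Z_\sigma)$ be the statement that no Dirichlet $L$-function of a real non-principal character vanishes in the half-plane $\Re s>\sigma$. The hypothesis of \cite{VX} implies $(Z_{1/2})$. The statement $(Z_{7/8})$ is part of the main theorem of the preprint \cite{OAI}. We keep the dependence on it explicit.

\begin{thm}\label{thmfekete}
Assume $(Z_\sigma)$. There is a constant $C_\sigma$ such that, for $d\geq C_\sigma$ and $Q\geq\exp(C_\sigma d^{14/15}\log d)$, the polynomial
$$
\sum_{n=1}^d\Big(\frac nq\Big)z^{n-1}
$$
is irreducible over $\Q$ for all primes $q\in(d,Q]$ outside a subset of relative size $O(d^{-2/5})$.
\end{thm}

\begin{proof}
Let $q$ be uniformly distributed among the primes in $(d,Q]$, and let $\P$ be the law of the vector $X_p:=(\frac pq)$. A non-trivial character of $\Omega$ takes at $X$ the value $(\frac aq)$, where $a>1$ is a product of distinct primes $p\leq d$. In particular $a\leq4^d$. As a function of the odd prime $q$, this symbol is a real non-principal Dirichlet character $\psi$ modulo $4a$. Under $(Z_\sigma)$ the explicit formula (\cite{Dav} \S\S19--20) gives
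$$
\sum_{q\leq x}\psi(q)\log q=O_\sigma\big(x^\sigma\log^2(4ax)\big)\qquad(x\geq2).
$$
There are at least $cQ/\log Q$ primes in $(d,Q]$. By partial summation, $\P$ is thus $\delta$-biased with $\delta=O_\sigma(Q^{\sigma-1}(d+\log Q)^3)$. For $C_\sigma$ large enough this gives
$$
\delta\leq Q^{(\sigma-1)/2}\leq\exp(-C_0d^{14/15}\log d),
$$
and Proposition~\ref{propbias} applies.
\end{proof}

\end{document}
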